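\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fx}{\mathbf{x}}
\newcommand{\fy}{\mathbf{y}}
\newcommand{\fs}{\mathbf{s}}
\newcommand{\ft}{\mathbf{t}}
\newcommand{\fm}{\mathbf{m}}
\newcommand{\fr}{\mathbf{r}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
\newcommand{\I}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
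\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[TASEP with smoothly varying speeds]{TASEP with smoothly varying speeds and the curved directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exact formulas, such as those of Matetski and Remenik, give access to TASEP when its jump rates are a sum of a particle term and a hole term.
We consider instead rates given by an arbitrary positive $C^2$ function of the rescaled particle and hole labels. This includes rates which depend smoothly on the site, for which no exact solution is known.
We prove that, for general initial data, the fluctuations along a non-degenerate characteristic converge under the 1:2:3 scaling. The limit is the directed landscape in a quadratic potential, whose strength is an explicit multiple of the mixed second derivative of the rate.
We also find the exact asymptotics of the exponential moments of the limit.
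As an application we show that, for step initial data, Tracy--Widom GUE fluctuations occur at almost every macroscopic point if and only if the rates have the exactly solvable form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{totally asymmetric simple exclusion process (TASEP)} is a system of particles on $\zz$, at most one per site. Each particle hops one step to the right after an exponential waiting time, provided that the target site is vacant.
When all rates are equal, its scaling limits are known.
Fluctuations have size $t^{1/3}$, and for step initial data they follow the Tracy--Widom GUE law \cite{Joh00}.
For general initial data they converge to the \emph{KPZ fixed point} \cite{MQR21}, and the associated last passage times converge to the \emph{directed landscape} \cite{DOV22,DV21}.

Exact solvability survives if the rate at which a particle and a hole are exchanged is the sum of a term attached to the particle and a term attached to the hole \cite{BP08,JR22}. We call such rates \emph{separable}.
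For particle-dependent speeds, Fredholm determinant formulas valid for general initial data were found by Matetski and Remenik \cite{MR25} and, in discrete time, also by Bisi, Liao, Saenz and Zygouras \cite{BLSZ23}.
The first of these papers raises the question of speeds following a smooth profile, with the expectation that the KPZ fixed point will again appear.
Solvable relatives of TASEP in inhomogeneous space were constructed in \cite{KPS19}, and they too exhibit Tracy--Widom fluctuations.

These methods do not reach the simplest inhomogeneous TASEP, in which a particle at site $k$ jumps at rate $c(k/N)$ for a smooth function $c$.
For this model, and for general macroscopic rate profiles, the law of large numbers has long been available \cite{CR97,RT08,GKS10,Cal15} (see \cite{BGS26} for recent progress). To our knowledge the fluctuations have remained open.
The medium is locally homogeneous, so in view of the solvable examples one might guess that only the scaling constants change.
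We will see that the exponents are indeed unchanged, but the limit laws are not.

\subsection*{Description of the main result}

We let hole $i$ and particle $j$ be exchanged at rate $\lambda(i/N,j/N)$, where $\lambda$ is any positive $C^2$ function.
Our main result, Thm.~\ref{thm:main}, describes the fluctuations along a characteristic, for general initial data and jointly in space and time. They converge to the evolution driven by the \emph{curved directed landscape}
\[
\cL^\kappa(\fy,\fs;\fx,\ft)=\sup_{\gamma(\fs)=\fy,\ \gamma(\ft)=\fx}\Big\{\ell(\gamma)+\int_\fs^\ft\kappa(r)\gamma(r)^2\,dr\Big\}.
\]
Here $\ell(\gamma)$ is the length of the path $\gamma$ in the directed landscape, and the \emph{curvature} $\kappa$ is an explicit positive multiple of $\lambda_{xy}$, evaluated along the characteristic.

It is easy to see why a correction could appear.
An optimal last passage path strays a distance $N^{2/3}$ from the characteristic.
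Over this distance the second derivatives of $\lambda$ change each weight by a relative amount $N^{-2/3}$, and over $N$ steps this adds up to $N^{1/3}$.
The difficulty is that $\lambda$ and its first derivatives have much larger effects, and they bend the characteristic. The system is therefore not a small perturbation of homogeneous TASEP.

The observation behind our proof is that \emph{along any characteristic there is a separable rate function which agrees with $\lambda$ to first order on the whole curve, and for which the curve is again a characteristic}.
This osculating model absorbs all the large terms, and what is left over is exactly a quadratic potential.
That separable models converge to the directed landscape was anticipated in \cite{MR25,DZ24}. We need this as a step, and we prove it from a hitting formula in the style of \cite{MR25} and the characterization theorem of Dauvergne and Zhang \cite{DZ24}.
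The potential may be repulsive, and then it competes at leading order with the parabolic decay of the landscape.
We control it under the natural condition that the characteristic has no conjugate points.

Two earlier ideas are close to this picture.
In the physics literature, Barraquand, Le Doussal and Rosso \cite{BLR20} related the KPZ equation with time-dependent noise to quadratic potentials and to a polymer with separable parameters.
The interpretation of inhomogeneous last passage problems in terms of Lorentzian geometry is used in \cite{BBS+06}.

\subsection*{Applications}

For step initial data we check that the hypotheses of the main result hold at almost every macroscopic point (Thm.~\ref{thm:step}).

We then show that the limit laws are new.
The ratio of the exponential moments of $\cL^\kappa(0,0;0,T)$ and $\cL^0(0,0;0,T)$ converges to $\sqrt{T/J(T)}$, where $J$ is the Jacobi field of the characteristic (Thm.~\ref{thm:mgf}).
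In particular, the whole function $\kappa$ can be recovered from one-point distributions.

Together these facts give a rigidity theorem (Thm.~\ref{thm:rigid}): the fluctuations are Tracy--Widom GUE at almost every point, for some centering and scaling, if and only if $\lambda$ is separable.
For site-dependent rates this means that $c$ is affine.

\subsection*{Outline}

Sec.~\ref{sec:examples} introduces the model and states the results for step initial data.
In Sec.~\ref{sec:formula} we derive a Fredholm determinant formula for separable rates.
Sec.~\ref{sec:scheme} contains the comparison with the osculating model, and the statement and proof of the main result.
The theorems of Sec.~\ref{sec:examples} are proved in Sec.~\ref{sec:application}.
The asymptotic analysis of the kernels is in the appendix.

\subsection*{Notation}

Elements of $\zz^2$ are called \emph{cells}. Cells and points of $\rr^2$ are ordered coordinatewise, $p<q$ means strict inequality in both coordinates, and $e_2=(0,1)$.
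Subscripts on $\lambda$ denote partial derivatives.
Kernels on $\zz$ are identified with operators on $\ell^2(\zz)$. We write $\chi_f$ for multiplication by $\uno{x\ge f}$ and set $\bar\chi_f=I-\chi_f$.
The constants $c,C$ do not depend on $N$ and may change from line to line.

\section{Motivating examples: step initial data}\label{sec:examples}

\subsection{The model and its characteristics}

Fix a bounded $C^2$ function $\lambda:\rr^2\to(0,\infty)$; only its values on a compact set will matter.
The particles are located at $X_t(1)>X_t(2)>\dotsm$. Particle $j$ jumps from site $i-j$ to site $i-j+1$, when the latter is empty, at rate $\lambda(i/N,j/N)$.
If $G(i,j)$ is the time of this jump, then
\begin{equation}\label{eq:inverse}
X_t(j)>i-j\quad\Longleftrightarrow\quad G(i,j)\le t.
\end{equation}
Let $(E_v)_{v\in\zz^2}$ be independent mean one exponential variables and put $\omega_v=E_v/\lambda(v/N)$.
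Let $L(u,v)$ be the maximal $\omega$-weight of an up-right lattice path from $u$ to $v$, endpoints included, with $L(u,v)=-\infty$ unless $u\le v$.
The usual last passage representation is
\[
G(v)=\max_{u\in\cB_N}L(u,v),\qquad \cB_N=\{(X_0(j)+j,j):\text{ particle $j$ is not blocked at time $0$}\}.
\]
For \emph{step initial data}, $X_0(j)=1-j$, we have $\cB_N=\{(1,1)\}$.

The \emph{action} of a Lipschitz curve with non-decreasing coordinates is
\begin{equation}\label{eq:action}
\int\frac{(\sqrt{\dot x}+\sqrt{\dot y})^2}{\lambda(x,y)}\,ds.
\end{equation}
We identify curves which differ by a reparametrization.
For $p\le q$ let $\Gamma(p,q)$ be the maximal action of a curve from $p$ to $q$.
The maximum is attained, $\Gamma$ is continuous, and the law of large numbers \cite{RT08,Cal15} states that
\begin{equation}\label{eq:lln}
N^{-1}L(\lfloor Np\rfloor,\lfloor Nq\rfloor)\longrightarrow\Gamma(p,q)\quad\text{in probability, for all }p<q.
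\end{equation}

A \emph{characteristic} is a solution $(x,y,a,b)(s)$, $s\in[0,S]$, of
\begin{equation}\label{eq:char}
\dot x=a^2,\quad\dot y=b^2,\quad\dot a=a^2\lambda_x(x,y),\quad\dot b=b^2\lambda_y(x,y),\qquad a,b>0,\quad a+b=\lambda(x,y).
\end{equation}
Every maximizing curve between points $p<q$ is a characteristic (Lem.~\ref{lem:EL}).
The \emph{KPZ time} and the \emph{curvature} of a characteristic are
\begin{equation}\label{eq:kappa}
\ft(s)=\int_0^s\Big(\frac1a+\frac1b\Big)ds',\qquad T=\ft(S),\qquad \kappa=\frac{2a^3b^3}{\lambda}\,\lambda_{xy}.
\end{equation}
We regard $\kappa$ as a function of $\ft\in[0,T]$. The \emph{Jacobi field} $J=J_\kappa$ is the solution of
\[
J''+\kappa J=0,\qquad J(0)=0,\quad J'(0)=1.
\]
We call a continuous function $\kappa$ on $[0,T]$ \emph{admissible} if $J>0$ on $(0,T]$.
By Jacobi's classical criterion, this is equivalent to
\begin{equation}\label{eq:positive}
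\int_0^T(\eta'^2-\kappa\eta^2)>0\qquad\text{for all non-zero }\eta\in H_0^1[0,T].
\end{equation}
A point $q\in(0,\infty)^2$ is \emph{regular} if there is only one maximizing curve from $0$ to $q$ and its curvature is admissible.

\subsection{The curved landscape}

The directed landscape \cite{DOV22} is a random continuous function $\cL(\fy,\fs;\fx,\ft)$, defined for $\fs<\ft$. We will use the following properties from that paper.
\begin{itemize}[leftmargin=0.6cm]
\item It has independent increments in time, satisfies the metric composition law, and is invariant under the 1:2:3 scaling.
\item $\cL(0,0;0,1)$ has the Tracy--Widom GUE law.
\item For fixed $\fs<\ft$, the field $\cL(\fy,\fs;\fx,\ft)+\frac{(\fx-\fy)^2}{\ft-\fs}$ is stationary in $(\fy,\fx)\in\rr^2$.
\item For times in a bounded interval there is an almost surely finite $Y$ such that \cite[Cor.~10.7]{DOV22}
\begin{equation}\label{eq:shape}
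\Big|\cL(\fy,\fs;\fx,\ft)+\frac{(\fx-\fy)^2}{\ft-\fs}\Big|\le Y\log^2(2+|\fx|+|\fy|).
\end{equation}
\end{itemize}
The \emph{length} of a continuous path $\gamma:[\fs,\ft]\to\rr$ is
\[
\ell(\gamma)=\inf\sum_k\cL(\gamma(r_{k-1}),r_{k-1};\gamma(r_k),r_k),
\]
where the infimum is over all partitions of $[\fs,\ft]$.
Almost surely any two points are joined by a \emph{geodesic}, a path whose length equals the value of $\cL$ at its endpoints. For fixed endpoints it is almost surely unique.
For continuous $\kappa$ we set
\begin{equation}\label{eq:curved}
\cL^\kappa(\fy,\fs;\fx,\ft)=\sup_{\gamma(\fs)=\fy,\ \gamma(\ft)=\fx}\Big\{\ell(\gamma)+\int_\fs^\ft\kappa\gamma^2\Big\},
\end{equation}
so that $\cL^0=\cL$.

\begin{thm}\label{thm:step}
Lebesgue almost every $q\in(0,\infty)^2$ is regular.
Let $q=(x,y)$ be regular, and let $\kappa$, $T$ and $a(S)$ be those of its maximizing characteristic.
Then, for step initial data, both
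\[
\frac{G(\lfloor Nq\rfloor)-N\Gamma(0,q)}{N^{1/3}}\qquad\text{and}\qquad\frac{N(x-y)-X_{N\Gamma(0,q)}(\lfloor Ny\rfloor)}{a(S)N^{1/3}}
\]
converge in distribution to $\cL^\kappa(0,0;0,T)$.
\end{thm}

\begin{thm}\label{thm:mgf}
For every admissible $\kappa$ on $[0,T]$,
\[
\lim_{\sigma\to\infty}\frac{\ee\,e^{\sigma\cL^\kappa(0,0;0,T)}}{\ee\,e^{\sigma\cL(0,0;0,T)}}=\sqrt{\frac{T}{J(T)}}.
\]
\end{thm}

Since $\kappa=-J''/J$, the laws of $\cL^\kappa(0,0;0,\ft)$, $\ft\le T$, determine $\kappa$.

\begin{thm}\label{thm:rigid}
Consider step initial data. Call $q$ a \emph{Tracy--Widom point} if there are $c_N\in\rr$ and $d_N>0$ such that $(G(\lfloor Nq\rfloor)-c_N)/d_N$ converges to the Tracy--Widom GUE law.
Then almost no $q$ with $\lambda_{xy}(q)\ne0$ is a Tracy--Widom point.
Almost every $q\in(0,\infty)^2$ is a Tracy--Widom point if and only if $\lambda(x,y)=a(x)+b(y)$ on $(0,\infty)^2$ for some functions $a,b$.
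\end{thm}

These three theorems are proved in Sec.~\ref{sec:application}. Here are some particular cases.

\subsection{Particle-dependent speeds}

If $\lambda(x,y)=v(y)$ we have the continuous time model of \cite{MR25} with speeds $v(j/N)$.
Then $\kappa=0$ on every characteristic, and the limit in Thm.~\ref{thm:main} is the KPZ fixed point, as expected there.

\subsection{Site-dependent speeds}

If a particle at site $k$ jumps at rate $c(k/N)$, then $\lambda(x,y)=c(x-y)$ and $\kappa=-2a^3b^3c''/c$.
The potential is confining where $c$ is convex and repulsive where $c$ is concave.
The Tracy--Widom law fails at almost every point with $c''(x-y)\neq0$.

For an explicit case, take a smooth bottleneck: $c$ has its global minimum at $0$, with $c(0)=1$ and $c''(0)>0$.
The unique maximizer from $0$ to $(x,x)$ is the diagonal. On it $a=b=\frac12$, $T=16x$ and $\kappa=-k$, where $k=c''(0)/32$.
So particle $\lfloor Nx\rfloor$ crosses the bottleneck at time $4Nx$, with fluctuations asymptotically distributed as $N^{1/3}\cL^{-k}(0,0;0,16x)$.
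Here $J(T)=\sinh(\sqrt kT)/\sqrt k>T$, and the argument of Sec.~\ref{sec:conclusion} shows that the limit is not of Tracy--Widom GUE type for any $x>0$.

\section{Fredholm determinant formula for separable rates}\label{sec:formula}

We need a formula with several sources and several targets, in which both rows and columns are inhomogeneous.
It is a relative of the random walk hitting formulas of \cite{MQR21,MR25,BLSZ23}.
We verify it directly through rank one perturbations, following the idea of \cite{NQR20}.
In this section the weights are geometric, so that all operators are bounded.

Fix $n,m\ge1$ and $\alpha_1,\dotsc,\alpha_n,\beta_1,\dotsc,\beta_m\in(0,1)$.
Give the cells $(i,j)$ independent weights, equal to $k\ge0$ with probability $(1-\alpha_i\beta_j)(\alpha_i\beta_j)^k$, and denote the last passage times by $L^{\rm g}$.
Let
\[
U_i(x,y)=(1-\alpha_i)\alpha_i^{y-x}\uno{y\ge x},\qquad D_j(x,y)=(1-\beta_j)\beta_j^{x-y}\uno{y\le x}.
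\]
These are commuting convolution operators on $\ell^2(\zz)$ with bounded inverses. The $U_i^{\pm1}$ are upper triangular and the $D_j^{\pm1}$ are lower triangular.
For $u=(i,j)$ with $1\le i\le n+1$ and $1\le j\le m+1$, and for $f\in\zz\cup\{-\infty\}$, put
\[
Q_u=U_1\dotsm U_{i-1}D_j\dotsm D_m,\qquad P_u^f=Q_u\chi_fQ_u^{-1}.
\]

Fix columns $1\le n_1<\dotsm<n_M=n$ and integers $g_1\le\dotsm\le g_M$. Fix also $f_1\in\zz$ and $f_2,\dotsc,f_n\in\zz\cup\{-\infty\}$ such that
\begin{equation}\label{eq:allowed}
f_k\le g_l\quad\text{whenever }k\le n_l.
\end{equation}
With $u_k=(k,1)$, set $A_l=P_{u_1}^{f_1}P_{u_2}^{f_2}\dotsm P_{u_{n_l}}^{f_{n_l}}$ and $R_l=U_1\dotsm U_{n_l}$.
On $\bigoplus_{l=1}^M\ell^2(\{x\ge g_l\})$ define the block operators
\begin{equation}\label{eq:TK}
\sT_{ll'}=\uno{l\le l'}\,\chi_{g_l}R_l^{-1}R_{l'}\chi_{g_{l'}},\qquad \sK_{ll'}=\chi_{g_l}R_l^{-1}(I-A_{l'})R_{l'}\chi_{g_{l'}}.
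\end{equation}
The operator $\sT$ is invertible because $(\sT-I)^M=0$.
The operator $\sK$ has finite rank. Indeed, $I-A_{l'}$ is a sum of terms which end with a factor $Q_{u_k}\bar\chi_{f_k}Q_{u_k}^{-1}$, and $\bar\chi_fW\chi_g$ has finite rank whenever the convolution operator $W$ has a rational symbol.

\begin{thm}\label{thm:formula}
Under \eqref{eq:allowed},
\begin{equation}\label{eq:formula}
\pp\big(f_k+L^{\rm g}(u_k,(n_l,m))\le g_l\text{ for all $l$ and all }k\le n_l\big)=\det(I-\sT^{-1}\sK).
\end{equation}
\end{thm}

\begin{proof}
We remove the cells one at a time, row by row.
A \emph{state} consists of an active cell $(i,j)$ and values $f_1,\dotsc,f_n$, with $f_1$ and $f_i$ finite. Its sources are $u_k=(k,j+1)$ for $k<i$ and $u_k=(k,j)$ for $k\ge i$.
Both sides of \eqref{eq:formula} make sense in every state, if we declare passage times from row $m+1$ to be $0$.
We prove the identity in all states which satisfy \eqref{eq:allowed}.

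\smallskip\noindent\underline{Step 1: recursion.}
Let $j\le m$ and $r=\alpha_i\beta_j$. Consider two moves:
\begin{enumerate}[label=(\alph*)]
\item replace $f_i$ by $f_i+1$;
\item move $u_i$ to $(i,j+1)$ and, if $i<n$, replace $f_{i+1}$ by $f_i\vee f_{i+1}$. The active cell becomes $(i+1,j)$, or $(1,j+1)$ if $i=n$.
\end{enumerate}
Only paths starting from $u_i$ use the active cell.
We condition on whether its weight is positive and use lack of memory. This shows that the probability in \eqref{eq:formula} equals $r$ times its value after (a) plus $1-r$ times its value after (b).

For the determinant, summing a geometric series gives
\[
D_j\chi_fU_i(x,y)=U_iD_j(x,y)\big(1-r^{(x\wedge y)-f+1}\big)\uno{x\wedge y\ge f}.
\]
Hence $D_j\chi_fU_i=rD_j\chi_{f+1}U_i+(1-r)\chi_fU_iD_j\chi_f$, or equivalently
\begin{equation}\label{eq:flip}
P^f_{(i,j)}=rP^{f+1}_{(i,j)}+(1-r)P^f_{(i,j+1)}P^f_{(i+1,j)}.
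\end{equation}
Insert this, with $f=f_i$, in each $A_l$ with $n_l\ge i$.
If $n_l>i$, the factor $P^f_{(i+1,j)}$ merges with the next one, since $P_u^fP_u^{f'}=P_u^{f\vee f'}$.
If $n_l=i$ it can be dropped: $Q_{(i+1,j)}^{-1}R_l=(D_j\dotsm D_m)^{-1}$ is lower triangular and $f\le g_l$, so $P^f_{(i+1,j)}R_l\chi_{g_l}=R_l\chi_{g_l}$.
The $A_l$ with $n_l<i$ are not affected by either move.
Thus $\sK=r\sK^{(a)}+(1-r)\sK^{(b)}$, where the superscript indicates the move.

The operator $P^f_{(i,j)}-P^{f+1}_{(i,j)}$ has rank one, and the factors to its left in $A_l$ do not depend on $l$. So $\sK-\sK^{(a)}$ has rank at most one.
A Fredholm determinant is affine along rank one directions. Therefore the determinant obeys the same recursion as the probability.

Move (b) preserves \eqref{eq:allowed}. So after a bounded number of moves, either (a) has violated \eqref{eq:allowed} or all the sources are in row $m+1$.
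The probability equals $0$ in the first case and $1$ in the second. It remains to check the same for the determinant.

\smallskip\noindent\underline{Step 2: violated states.}
Let $l$ be the first index with $n_l\ge i$ and write $g=g_l$. We have $f_i=g+1$, while $f_k\le g$ for $i<k\le n_l$.
If $W$ is upper triangular and $f'\le f$, then $\chi_fW\chi_{f'}=\chi_fW$. Hence $A_l=P_{u_1}^{f_1}\dotsm P_{u_i}^{g+1}$.
Write $Q_{u_i}^{-1}R_l=UD^{-1}$, where $U=U_i\dotsm U_{n_l}$ and $D=D_j\dotsm D_m$. Note that
\begin{equation}\label{eq:upperblocks}
(\sT-\sK)_{hh'}=\chi_{g_h}R_h^{-1}A_{h'}R_{h'}\chi_{g_{h'}}\qquad\text{for }h\le h'.
\end{equation}
The column vector $D\delta_g$ is supported on $\{x\ge g\}$, and $A_lR_lD\delta_g=0$ because $\chi_{g+1}U\delta_g=0$.
So the upper left $l\times l$ corner of $\sT-\sK$ has a non-trivial kernel.
This corner is a finite rank perturbation of an invertible operator, so it also annihilates a non-zero row vector $(\phi_1,\dotsc,\phi_l)$.

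The row vector $\rho=\sum_{h\le l}\phi_hR_h^{-1}A_lQ_{u_i}$ is supported on $\{y>g\}$, and therefore so is $\rho U$.
The $l$-th block column gives $\rho UD^{-1}\chi_g=0$. Since $D$ is lower triangular, $\rho U=(\rho UD^{-1})D$ is supported on $\{y<g\}$.
Hence $\rho=0$.
For $h'>l$ the product $A_{h'}$ begins with $A_l$, so by \eqref{eq:upperblocks} the vector $(\phi_1,\dotsc,\phi_l,0,\dotsc,0)$ is a left null vector of $\sT-\sK$.
The determinant vanishes.

\smallskip\noindent\underline{Step 3: final states.}
When all sources are in row $m+1$, no $D_j$ appears and all the kernels are upper triangular.
The diagonal of $I-A_l$ is $1-\prod_{k\le n_l}\uno{x\ge f_k}$, which vanishes for $x\ge g_l$ by \eqref{eq:allowed}.
So all the blocks of $\sT^{-1}\sK$ are strictly upper triangular. Its powers have trace zero, and the determinant is $1$.
\end{proof}

\section{The osculation scheme}\label{sec:scheme}

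\subsection{Setting}

Throughout this section we fix a characteristic from $p=(x_0,y_0)$ to $q$, continued slightly beyond both ends. We also fix a compact rectangle $\cR$ which contains it in its interior.
Since $x(s)$ and $y(s)$ are strictly increasing, we may regard $a$ as a function of $x$ and $b$ as a function of $y$. We extend these two functions continuously to $\rr$ by constants, and set $z_0=\frac14(\inf a\wedge\inf b)$.
For $|z|\le z_0$ and a cell $v=(i,j)$ define
\begin{equation}\label{eq:coords}
\begin{aligned}
\fm_z(v)&=N^{2/3}\Big(\int_{x_0}^{i/N}\frac{dx}{a(x)+z}+\int_{y_0}^{j/N}\frac{dy}{b(y)-z}\Big),\\
\fx_z(v)&=\frac{N^{1/3}}2\Big(\int_{x_0}^{i/N}\frac{dx}{(a(x)+z)^2}-\int_{y_0}^{j/N}\frac{dy}{(b(y)-z)^2}\Big),\\
\ft_z(v)&=\int_{x_0}^{i/N}\frac{dx}{(a(x)+z)^3}+\int_{y_0}^{j/N}\frac{dy}{(b(y)-z)^3}.
\end{aligned}
\end{equation}
We omit the subscript when $z=0$.
On the characteristic $\fx=0$, the coordinate $\ft$ is the KPZ time, and $N^{-2/3}\fm$ is the action accumulated from $p$. The differential of the latter is $\lambda\,ds=ab\,d\ft$.
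We write $v_N\to(\fx,\ft)$ to mean that $\fx(v_N)\to\fx$ and $\ft(v_N)\to\ft$.

The separable rate function $a(x)+b(y)$ osculates $\lambda$ in the following sense.

\begin{lem}\label{lem:osc}
Let $\xi=\int_{x_0}^xa^{-2}-\int_{y_0}^yb^{-2}$.
As $(x,y)$ tends to the point of the characteristic with KPZ time $\ft$, and uniformly in $\ft\in[0,T]$,
\[
\frac{a(x)+b(y)}{\lambda(x,y)}=1+\Big(\frac{\kappa}{ab}(\ft)+o(1)\Big)\frac{\xi^2}4.
\]
\end{lem}

\begin{proof}
Write $(x,y)=(x(s_1),y(s_2))$, so that $\xi=s_1-s_2$. The function
\[
\Lambda(s_1,s_2)=\lambda(x(s_1),y(s_2))-a(x(s_1))-b(y(s_2))
\]
is $C^2$. By \eqref{eq:char} it vanishes on the diagonal, together with its gradient.
Differentiating $\partial_1\Lambda(s,s)=0$ gives $\partial_1^2\Lambda=-\partial_1\partial_2\Lambda=-a^2b^2\lambda_{xy}$ on the diagonal.
By Taylor's formula, $-\Lambda/\lambda=\big(\frac{a^2b^2\lambda_{xy}}{2\lambda}+o(1)\big)\xi^2$. Now compare with \eqref{eq:kappa}.
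\end{proof}

Our hypotheses on the initial data are the following.

\begin{assumption}\label{assum}
There are $\nu\in[-\infty,\infty)$ and a function $\fh_0:\rr\to[-\infty,\infty)$, not identically $-\infty$, for which the following hold.
\begin{enumerate}[label=(\roman*)]
\item $|X_0(j)|\le C(N+j)$. The action of the characteristic is strictly larger than that of any other curve from a limit point of $N^{-1}\cB_N$ to $q$.
\item Suppose that $u_N\in\cB_N$ and $u_N/N\to p$ along a subsequence.
If $\fx(u_N)\to\fy$, then $\limsup(-\fm(u_N))\le\fh_0(\fy)$.
If $|\fx(u_N)|\to\infty$, then $\limsup(-\fm(u_N))/\fx(u_N)^2\le\nu$.
\item If $\fh_0(\fy)>-\infty$, there are $u_N\in\cB_N$ with $u_N\to(\fy,0)$ and $-\fm(u_N)\to\fh_0(\fy)$.
\item $\int_0^T(\eta'^2-\kappa\eta^2)>\nu\,\eta(0)^2$ for every non-zero $\eta\in H^1[0,T]$ with $\eta(T)=0$. Here $-\infty\cdot0=0$.
\end{enumerate}
\end{assumption}

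Condition (i) says that $q$ is not on a shock, and (iv) says that no shock is being born at $q$.
Conditions (ii) and (iii) are the usual convergence of the rescaled initial data in the sense of hypographs, together with a quadratic bound.
Step initial data corresponds to $\nu=-\infty$ and to the narrow wedge $\fh_0$, which is $0$ at the origin and $-\infty$ elsewhere.
Initial data which follows a smooth density profile with values in $(0,1)$ gives $\fh_0(\fy)=\nu\fy^2$, and perturbations on the KPZ scale are added to this parabola.

\subsection{The osculating model}

Let $\omega^0_v=E_v/(a(i/N)+b(j/N))$ for $v=(i,j)$, and let $L^0$ denote the corresponding last passage times. Set
\[
\cL_{N,z}(u,v)=N^{-1/3}L^0(u,v)-\fm_z(v)+\fm_z(u),\qquad\cL_N=\cL_{N,0}.
\]
All the cells considered below are within distance $CN$ of the origin.
The following consequence of Thm.~\ref{thm:formula} is proved in Appdx.~\ref{sec:kernels}.

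\begin{prop}\label{prop:rows}
Let $z=z_N\in[-z_0,z_0]$. Let $u_1,\dotsc,u_K$ be cells on a common row, and let $v_1,\dotsc,v_M$ be cells on a common row, all depending on $N$.
Assume that
\[
\fx_z(v_l)-\fx_z(u_k)\to\fx_l-\fy_k\qquad\text{and}\qquad\ft_z(v_l)-\ft_z(u_k)\to\ft>0,
\]
where $\fy_1<\dotsm<\fy_K$ and $\fx_1<\dotsm<\fx_M$.
Then for all real $\mathbf f_k,\mathbf g_l$,
\[
\pp\big(\mathbf f_k+\cL_{N,z}(u_k,v_l)\le\mathbf g_l\ \ \forall k,l\big)\longrightarrow\pp\big(\mathbf f_k+\cL(\fy_k,0;\fx_l,\ft)\le\mathbf g_l\ \ \forall k,l\big).
\]
\end{prop}

To pass from fixed cells to maxima over cells we use an inequality of Ottaviani type.

\begin{lem}\label{lem:maximal}
Let $\mathcal U,\mathcal V$ be finite sets of cells.
Suppose that cells $u^-$ and $v^+$ are assigned to each $u\in\mathcal U$ and $v\in\mathcal V$, in such a way that
\[
\pp\big(\cL_{N,z}(u^-,u-e_2)\ge-\eta\big)\ge\varrho,\qquad\pp\big(\cL_{N,z}(v+e_2,v^+)\ge-\eta\big)\ge\varrho.
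\]
Then for all $h\in\rr$, with maxima taken over $\mathcal U\times\mathcal V$,
\[
\varrho^2\,\pp\big(\max\cL_{N,z}(u,v)>h\big)\le\pp\big(\max\cL_{N,z}(u^-,v^+)>h-2\eta-CN^{-1/3}\big).
\]
\end{lem}

\begin{proof}
Reveal the rows from the top down, and stop as soon as a pair with $\cL_{N,z}(u,v)>h$ is found.
The rows below $u$ are independent of what has been revealed, and $L^0(u^-,v)\ge L^0(u^-,u-e_2)+L^0(u,v)$.
So $\cL_{N,z}(u^-,v)>h-\eta-CN^{-1/3}$ with conditional probability at least $\varrho$.
Now apply the same argument to the pairs $(u^-,v)$, revealing the rows from the bottom up.
\end{proof}

The next bound is a discrete form of the upper bound in \eqref{eq:shape}.
It retains the exact coefficient of the parabola for all transversal displacements of size $o(N)$, which is what a repulsive potential requires.

\begin{lem}\label{lem:global}
There is a tight sequence of random variables $Y_N\geq0$ with the following property. For all $u\le v$ in $N\cR$ and all integers $|\theta|\le z_0N^{1/3}$,
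\begin{multline}\label{eq:global}
\cL_N(u,v)\le-2\theta\big(\fx(v)-\fx(u)\big)+\theta^2\big(\ft(v)-\ft(u)\big)+C|\theta|^3N^{-1/3}\\
+Y_N\log^2\big(2+|\theta|+|\fx(u)|+|\fx(v)|\big).
\end{multline}
\end{lem}

\begin{proof}
Write $a_i=a(i/N)$ and $b_j=b(j/N)$. Given $u\le v$, let
\[
\mu(z)=\sum_i\frac1{a_i+z}+\sum_j\frac1{b_j-z},
\]
where the sums are over the columns and rows of the rectangle $[u,v]$.
For $-2z_0\le z<z'\le2z_0$ we have
\begin{equation}\label{eq:rains}
\ee\,e^{(z'-z)L^0(u,v)}\le\prod_i\frac{a_i+z'}{a_i+z}\prod_j\frac{b_j-z}{b_j-z'}=\exp\int_z^{z'}\mu.
\end{equation}
This comes from an identity of Rains \cite{Rai00}, and we recall the argument of \cite{EJS20}.
Add a row of exponential weights with rates $a_i+z'$ below the rectangle, a column with rates $b_j-z$ to its left, and a zero weight at the corner. This can only increase the passage time.
The factor $e^{(z'-z)W}$, where $W$ is the total weight of the new row, changes the rates of that row to $a_i+z$ and produces the first product.
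The resulting model is stationary. By the Burke property \cite{Emr16}, its passage time minus $W$ is a sum of independent exponentials with rates $b_j-z$, which produces the second product.

Let $|z|\le z_0$. Apply \eqref{eq:rains} to the interval $[z,z+N^{-1/3}]$ if $\mu'(z)\le0$, and to $[z-N^{-1/3},z]$ otherwise.
Since $\mu''\le CN$ and $\mu(z)=N^{1/3}(\fm_z(v)-\fm_z(u))+O(1)$, we obtain
\begin{equation}\label{eq:expmoment}
\ee\,e^{\cL_{N,z}(u,v)}\le C.
\end{equation}

The level curves of $\fx_z$ are increasing, with slopes bounded away from $0$ and $\infty$.
So for each value $k$ taken by $\lfloor\fx_z\rfloor$ on $N\cR$, we can choose cells $w_k^\pm$ of norm at most $CN$ with $\lfloor\fx_z(w_k^\pm)\rfloor=k$ and
\[
w_k^-+(N,N)\le u\le w_k^+-(N,N)\qquad\text{for all }u\in N\cR.
\]
Put $u^\pm=w^\pm_{\lfloor\fx_z(u)\rfloor}$.
By Prop.~\ref{prop:rows} with $K=M=1$, applied along subsequences, the variables $\cL_{N,z}(u^-,u-e_2)$ and $\cL_{N,z}(u+e_2,u^+)$ are tight uniformly in $z$ and $u$.
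So Lem.~\ref{lem:maximal} applies with $\varrho=\frac12$ and a fixed $\eta$.

Now take $z=\theta N^{-1/3}$. Then $|\fx_z-\fx|\le C|\theta|$ on $N\cR$, so for $R\ge2\vee|\theta|$ the cells with $|\fx|\le R$ involve at most $CR$ values of $k$.
Lem.~\ref{lem:maximal} and \eqref{eq:expmoment} give
\[
\pp\big(\max\{\cL_{N,z}(u,v):u,v\in N\cR,\ |\fx(u)|,|\fx(v)|\le R\}>h\big)\le CR^2e^{-h}.
\]
Take $h=y\log R$ and sum over $|\theta|\le R$ and over integers $R\ge2$. The total is at most $C\sum_RR^{3-y}$, which tends to $0$ as $y\to\infty$.
This bounds $\cL_{N,z}(u,v)$ by the last term of \eqref{eq:global}.
The other terms come from the expansion $\fm_z-\fm=-2\theta\fx+\theta^2\ft+O(|\theta|^3N^{-1/3})$.
\end{proof}

We identify the joint limit of the $\cL_N$ by means of the following result.
Let NW be the set of functions $f:\rr\to\mathbb Q\cup\{-\infty\}$ for which $\{f>-\infty\}$ is a non-empty finite subset of $\mathbb Q$.

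\begin{thm}[{\cite[Thm.~1.3]{DZ24}}]\label{thm:DZ}
Let $\mathcal K_{\fs,\ft}$, for rational $\fs\le\ft$, be random maps from {\rm NW} to upper semicontinuous functions. Suppose that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\mathcal K_{\fs,\ft}f$ has the law of the KPZ fixed point at time $\ft-\fs$ started from $f$;
\item maps corresponding to disjoint time intervals are independent;
\item $g\le\mathcal K_{\fs,r}f$ implies $\mathcal K_{r,\ft}g\le\mathcal K_{\fs,\ft}f$, for $\fs\le r<\ft$ and $f,g\in{\rm NW}$;
\item $\mathcal K_{\fs,\ft}(f+c)=\mathcal K_{\fs,\ft}f+c$ for $c\in\mathbb Q$.
\end{enumerate}
Then there is a directed landscape $\cL$ such that, almost surely, $\mathcal K_{\fs,\ft}f(\fx)=\sup_\fy\{f(\fy)+\cL(\fy,\fs;\fx,\ft)\}$ for all $f$, $\fx$ and $\fs<\ft$.
\end{thm}

For $(\fx,\ft)\in\rr^2$ we define a cell $[\fx,\ft]_N$ as follows.
Its row is the integer part of the ordinate of the point at which the coordinates \eqref{eq:coords} equal $(0,\ft)$. Within that row, its $\fx$-coordinate is the closest to $\fx$.
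Then $[\fx,\ft]_N\to(\fx,\ft)$, and the row depends only on $\ft$.

\begin{prop}\label{prop:coupling}
Fix countably many sequences of pairs of cells, each satisfying
\begin{equation}\label{eq:pair}
u_N\to(\fy,\fs),\qquad v_N\to(\fx,\ft),\qquad\fs<\ft.
\end{equation}
Every subsequence of $N$ has a further subsequence along which the weights can be coupled with a directed landscape so that, almost surely:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cL_N(u_N,v_N)\to\cL(\fy,\fs;\fx,\ft)$ for each of the fixed sequences;
\item $\limsup\cL_N(u_N,v_N)\le\cL(\fy,\fs;\fx,\ft)$ along every sequence or subsequence satisfying \eqref{eq:pair};
\item $\sup_NY_N<\infty$, and the convergence in \eqref{eq:lln} holds for all rational endpoints.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal U,\mathcal V$ be closed rational boxes in the $(\fx,\ft)$-plane, with $\mathcal U$ strictly earlier than $\mathcal V$. Let $Z_N(\mathcal U,\mathcal V)$ be the maximum of $\cL_N(u,v)$ over cells whose coordinates lie in these boxes.
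Consider the countable family formed by these maxima, the variables in (a) and (c), and the variables $\cL_N([\fy,\fs]_N+e_2,[\fx,\ft]_N)$ with rational arguments.
Along a subsequence they converge jointly in law in $[-\infty,\infty]$. By Skorokhod's theorem we may assume that they converge almost surely.
This gives (c).

Call $\mathcal M(\fy,\fs;\fx,\ft)$ the limit of the last group of variables.
For rational $\fx$ put $\mathcal K_{\fs,\ft}f(\fx)=\max_\fy\{f(\fy)+\mathcal M(\fy,\fs;\fx,\ft)\}$, and let $\mathcal K_{\fs,\fs}f=f$.
By Prop.~\ref{prop:rows}, $\mathcal K_{\fs,\ft}f$ has the finite dimensional distributions of the KPZ fixed point. So it extends continuously to $\rr$ and satisfies (1).
Disjoint time intervals use disjoint rows, which gives (2).
Concatenation of paths gives the reverse triangle inequality for $\mathcal M$, and hence (3). Property (4) is clear.
By Thm.~\ref{thm:DZ}, $\mathcal M$ is the restriction of a directed landscape $\cL$.

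Let $Z=\lim Z_N(\mathcal U,\mathcal V)$. Using rational points we see that $Z\ge\max_{\mathcal U\times\mathcal V}\cL$.
For the converse take a small rational $\delta>0$ and consider the grid $\delta^2\zz\times\delta^3\zz$.
To a cell $u$ assign $u^-=[w]_N+e_2$, where the grid point $w$ is at spatial distance at most $\delta^2$ from $u$ and precedes it by a time in $[\delta^3,2\delta^3]$.
Define $v^+=[w']_N$ in the same way, with $w'$ later than $v$.
By Prop.~\ref{prop:rows} and scale invariance, Lem.~\ref{lem:maximal} applies for large $N$ with $\eta=\sqrt\delta$ and $\varrho=\varrho_\delta$, where $\varrho_\delta\to1$ as $\delta\to0$.
The maximum on its right hand side involves finitely many rational points.
Letting $N\to\infty$ and then $\delta\to0$, and using the continuity of $\cL$, we find that $Z$ is stochastically dominated by $\max_{\mathcal U\times\mathcal V}\cL$.
The two are therefore equal almost surely. Shrinking the boxes gives (b).

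Finally, the limit of each fixed sequence is at most $\cL(\fy,\fs;\fx,\ft)$ by (b), and it has the same law by Prop.~\ref{prop:rows}. This gives (a).
\end{proof}

\subsection{Main result: convergence to the curved landscape}

\subsubsection{Preliminaries}

In this part we fix an outcome for which (a)--(c) of Prop.~\ref{prop:coupling} hold. Constants may depend on it.

The coordinate $\ft$ increases strictly along an up-right path $\pi_N$. So the points $(\fx(v),\ft(v))$, $v\in\pi_N$, define by linear interpolation a function $\gamma_N$ of time, which we extend by constants.
We write $R_N=\max|\gamma_N|$. If $\pi_N$ goes from $u_N$ to $v_N$, its rescaled weights in the two models are
\[
\ell_N^0=N^{-1/3}\sum_{v\in\pi_N}\omega_v^0-\fm(v_N)+\fm(u_N),\qquad\ell_N=N^{-1/3}\sum_{v\in\pi_N}\omega_v-\fm(v_N)+\fm(u_N).
\]
In the next two lemmas $\pi_N\subset N\cR$, $\ft(u_N)\to\fs$ and $\ft(v_N)\to\ft$, with $0\le\fs<\ft\le T$.

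\begin{lem}\label{lem:compact}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $\fx(u_N)$ is bounded and $\ell_N^0\ge-C$. Then $R_N$ is bounded. Along a subsequence, $\gamma_N$ converges uniformly to a path $\gamma$, and $\limsup\ell^0_N\le\ell(\gamma)$.
\item Suppose that $R_N\to\infty$, $R_N=o(N^{1/3})$ and $\ell_N^0\ge-CR_N^2$. Along a subsequence, $\gamma_N/R_N$ converges uniformly to some $\eta\in H^1[\fs,\ft]$, and $\limsup\ell_N^0/R_N^2\le-\int_\fs^\ft\eta'^2$.
\end{enumerate}
\end{lem}

\begin{proof}
If we cut $\pi_N$ at finitely many cells, then $\ell_N^0$ is at most the sum of the values of $\cL_N$ over the pieces. We bound each of these by \eqref{eq:global}, with $\theta=0$ unless we say otherwise.

(i) Cut at a cell where $|\gamma_N|=R_N$, and use $\theta=\pm\lfloor\delta R_N\rfloor$ on the first piece.
Since $R_N\le CN^{1/3}$, for a small fixed $\delta$ this gives $\ell_N^0\le-\delta R_N^2+C(1+R_N)$. So $R_N$ is bounded.

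Next cut at any two cells and use $\pm\theta$ on the middle piece, for a fixed integer $\theta\ge1$. With $\Delta$ denoting increments over that piece, we get
\[
2\theta|\Delta\gamma_N|\le C\log^2(2+\theta)+\theta^2\Delta\ft+o(1),
\]
uniformly in the two cells.
As $\theta$ is arbitrary, the $\gamma_N$ are equicontinuous.
If $\gamma$ is a subsequential limit, cut along any partition of $[\fs,\ft]$ and use Prop.~\ref{prop:coupling}(b). This gives $\limsup\ell_N^0\le\ell(\gamma)$.

(ii) Let $\eta_N=\gamma_N/R_N$, and use $\theta=\lfloor\vartheta R_N\rfloor$ for a fixed real $\vartheta$. The last two terms of \eqref{eq:global} are then $o(R_N^2)$.
As in (i) we get $2|\vartheta||\Delta\eta_N|\le C+\vartheta^2\Delta\ft+o(1)$, and hence a subsequential uniform limit $\eta$.
Given a partition, take $\vartheta=\Delta\eta/\Delta\ft$ on each piece. Then
\[
-C\le\limsup\ell^0_N/R_N^2\le-\sum\frac{(\Delta\eta)^2}{\Delta\ft}.
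\]
These sums are thus bounded over all partitions. This means that $\eta\in H^1$, and their supremum is $\int\eta'^2$.
\end{proof}

\begin{lem}\label{lem:potential}
If $R_N=o(N^{1/3})$, then $|\ell_N-\ell_N^0|\le CR_N^2$.
Suppose in addition that $\ell_N^0\ge-o(N^{2/3})$, and that $\gamma_N/\rho_N\to\eta$ uniformly for some $\rho_N>0$. Then
\[
\frac{\ell_N-\ell_N^0}{\rho_N^2}\longrightarrow\int_\fs^\ft\kappa\eta^2.
\]
\end{lem}

\begin{proof}
The path stays within $o(N)$ of the characteristic dilated by $N$.
Let $\mu_N$ be the measure $N^{-1}\sum_{v\in\pi_N}\omega_v^0\,\delta_{\ft(v)}$.
Since $\omega_v/\omega_v^0$ is the ratio appearing in Lem.~\ref{lem:osc}, and $\xi/2=N^{-1/3}\fx$,
\[
\ell_N-\ell_N^0=\int\Big(\frac\kappa{ab}+o(1)\Big)\gamma_N^2\,d\mu_N.
\]
By \eqref{eq:global} with $\theta=0$, we have $\mu_N(I)\le\int_{I\cap[\fs,\ft]}ab\,d\ft+o(1)$ for every interval $I$. This proves the first claim.
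The lower bound on $\ell_N^0$ says that the total mass of $\mu_N$ is at least $\int_\fs^\ft ab\,d\ft-o(1)$.
Hence $\mu_N$ converges weakly to $ab\,d\ft$ on $[\fs,\ft]$, and the second claim follows.
\end{proof}

\subsubsection{Statement}

Define
\[
\fh_N(v)=N^{-1/3}G(v)-\fm(v),\qquad\fh^\kappa(\ft,\fx)=\sup_{\fy\in\rr}\big\{\fh_0(\fy)+\cL^\kappa(\fy,0;\fx,\ft)\big\}.
\]

\begin{thm}\label{thm:main}
Suppose that Assum.~\ref{assum} holds, and let $\kappa$ be given by \eqref{eq:kappa}.
If $u_N\to(\fy,\fs)$ and $v_N\to(\fx,\ft)$ with $0\le\fs<\ft\le T$, then
\begin{align}
\fh_N(v_N)&\longrightarrow\fh^\kappa(\ft,\fx),\label{eq:main1}\\
N^{-1/3}L(u_N,v_N)-\fm(v_N)+\fm(u_N)&\longrightarrow\cL^\kappa(\fy,\fs;\fx,\ft).\label{eq:main2}
\end{align}
The convergence is in distribution, jointly over any finite collection of such sequences. The limits are almost surely finite.
\end{thm}

\begin{rem}\label{rem:main}
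\leavevmode
\begin{enumerate}[label=(\alph*)]
\item To read the result in terms of particles, let $v_N=(i,j)$ and $t=N^{1/3}\fm(v_N)+O(1)$, and evaluate $a$ at KPZ time $\ft$.
Decreasing $i$ by $\lfloor aN^{1/3}\fr\rfloor$ decreases $\fm$ by $\fr+o(1)$ and does not change the limit of $v_N$.
So by \eqref{eq:inverse} and \eqref{eq:main1}, $(i-j-X_t(j))/(aN^{1/3})$ converges to $\fh^\kappa(\ft,\fx)$, again jointly.
\item When $\kappa=0$, the process $\fh^\kappa$ is the KPZ fixed point started from $\fh_0$.
\item The theorem does not cover shocks, conjugate points, or rates which are not $C^2$. We also do not treat rates which depend on time, or the discrete time variants of \cite{MR25}.
\end{enumerate}
\end{rem}

\subsubsection{Proof of Thm.~\ref{thm:main}}

Choose a countable dense subset of the graph of $\fh_0$ over $\{\fh_0>-\infty\}$. For each of its points choose a sequence as in Assum.~\ref{assum}(iii).
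Add to these the sequences in the statement, and the sequences $[w]_N$ and $[w]_N+e_2$ for rational $w$.
Apply Prop.~\ref{prop:coupling} to all time-ordered pairs from this family.
It suffices to prove almost sure convergence in the resulting coupling. We begin with \eqref{eq:main1}.

\smallskip\noindent\underline{Step 1: lower bound.}
Let $\gamma:[0,\ft]\to\rr$ be a path ending at $\fx$, with $\fh_0(\gamma(0))+\ell(\gamma)>-\infty$.
Fix $n$, and take a partition of $[0,\ft]$ with mesh at most $1/n$ and rational interior times.
By the continuity of $\cL$, there are points $w_0,\dotsc,w_k=(\fx,\ft)$ at these times, within $1/n$ of $\gamma$, with the following properties. The interior points are rational, $w_0$ comes from the chosen subset of the graph, and
\[
\fh_0(w_0)\ge\fh_0(\gamma(0))-\tfrac1n,\qquad\sum_i\cL(w_{i-1};w_i)\ge\ell(\gamma)-\tfrac1n.
\]
Join the corresponding cells by $\omega^0$-optimal paths, stepping from $[w_i]_N$ to $[w_i]_N+e_2$ at each interior point. This gives a path from some $u_N'\in\cB_N$ to $v_N$.

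Now let $n=n(N)\to\infty$ slowly enough. By Prop.~\ref{prop:coupling}(a),
\[
\liminf(-\fm(u'_N))\ge\fh_0(\gamma(0)),\qquad\liminf\ell_N^0\ge\ell(\gamma).
\]
By Lem.~\ref{lem:compact}(i) the $\gamma_N$ are precompact, and by construction their only possible limit is $\gamma$.
Since $\fh_N(v_N)\ge-\fm(u_N')+\ell_N$, Lem.~\ref{lem:potential} with $\rho_N=1$ yields
\[
\liminf\fh_N(v_N)\ge\fh_0(\gamma(0))+\ell(\gamma)+\int_0^\ft\kappa\gamma^2.
\]
Taking the supremum over $\gamma$ gives $\liminf\fh_N(v_N)\ge\fh^\kappa(\ft,\fx)>-\infty$.

\smallskip\noindent\underline{Step 2: macroscopic localization.}
From now on $\pi_N$ is the path which attains $G(v_N)$, and $u'_N\in\cB_N$ is its starting cell. Thus $\fh_N(v_N)=-\fm(u'_N)+\ell_N$.
Let $q'=\lim v_N/N$, which is a point of the characteristic.
Let $w_N\in\pi_N$, and pass to a subsequence along which $u'_N/N\to p'$ and $w_N/N\to w$.

The passage time $L(u,v)$ is monotone in $u$ and in $v$, and $\Gamma$ is continuous. So Prop.~\ref{prop:coupling}(c) and Assum.~\ref{assum}(iii) give
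\[
\Gamma(p',w)+\Gamma(w,q')\ge\limsup N^{-1}G(v_N)\ge\Gamma(p,q').
\]
Concatenate maximizers from $p'$ to $w$ and from $w$ to $q'$ with the rest of the characteristic. The action of this curve is at least that of the characteristic.
By Assum.~\ref{assum}(i) the two coincide.
Hence $u_N'/N\to p$, $\pi_N\subset N\cR$ for large $N$, and $R_N=o(N^{1/3})$.

\smallskip\noindent\underline{Step 3: localization on the KPZ scale.}
Assum.~\ref{assum}(ii) gives $-\fm(u'_N)\le C(1+R_N^2)$.
Together with Step 1 and the first part of Lem.~\ref{lem:potential}, this implies that $\ell_N^0\ge-C(1+R_N^2)$.

Suppose that $R_N\to\infty$ along a subsequence.
By Lem.~\ref{lem:compact}(ii) we may assume that $\gamma_N/R_N\to\eta\in H^1[0,\ft]$. Here $\max|\eta|=1$ and $\eta(\ft)=0$.
We combine Step 1, Assum.~\ref{assum}(ii), Lem.~\ref{lem:compact}(ii) and Lem.~\ref{lem:potential} with $\rho_N=R_N$, and obtain
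\[
0\le\limsup\frac{\fh_N(v_N)}{R_N^2}\le\nu\,\eta(0)^2-\int_0^\ft(\eta'^2-\kappa\eta^2).
\]
After extending $\eta$ by zero to $[0,T]$, this contradicts Assum.~\ref{assum}(iv). So $R_N$ is bounded.

\smallskip\noindent\underline{Step 4: upper bound.}
We now know that $\ell_N^0\ge-C$. By Lem.~\ref{lem:compact}(i), any subsequence has a further one along which $\gamma_N$ converges to a path $\gamma$ ending at $\fx$.
Along it, Assum.~\ref{assum}(ii) and Lems.~\ref{lem:compact} and \ref{lem:potential} give
\[
\limsup\fh_N(v_N)\le\fh_0(\gamma(0))+\ell(\gamma)+\int_0^\ft\kappa\gamma^2\le\fh^\kappa(\ft,\fx).
\]
The middle expression is not $+\infty$. With Step 1, this proves \eqref{eq:main1} and the finiteness of the limit.

\smallskip
For \eqref{eq:main2}, note that the part of the characteristic between times $\fs$ and $\ft$ is the only maximizer between its endpoints, by Assum.~\ref{assum}(i). By Assum.~\ref{assum}(iv), the form $\int(\eta'^2-\kappa\eta^2)$ is positive on $H_0^1[\fs,\ft]$.
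So the same four steps apply, in the same coupling, with the single source $u_N$, no initial term, and $\eta(\fs)=0$ in Step 3.\qed

\section{Application to step initial data}\label{sec:application}

\subsection{Regular points}

\begin{lem}\label{lem:EL}
Every maximizer of \eqref{eq:action} between points $p<q$ is a characteristic, and its curvature satisfies $\int_0^T(\eta'^2-\kappa\eta^2)\ge0$ for all $\eta\in H_0^1[0,T]$.
If the partial derivative $\partial\Gamma(p,q)/\partial q_1$ exists, then the maximizer is unique.
\end{lem}

\begin{proof}
Parametrize the curve by $x+y$. This gives a control problem with state $x$ and control $\dot x=\upsilon\in[0,1]$.
By Pontryagin's maximum principle there are $\psi_0\in\{0,1\}$ and a Lipschitz costate $\psi$ such that, almost everywhere, $\upsilon$ maximizes
\[
\psi\upsilon+\psi_0\lambda^{-1}\big(1+2\sqrt{\upsilon(1-\upsilon)}\big).
\]
If $\psi_0=0$, then $\psi$ is a non-zero constant and $\upsilon$ is identically $0$ or $1$. This is impossible because $p<q$.
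So $\psi_0=1$, and $\upsilon$ is continuous with values in $(0,1)$.

The curve is therefore $C^1$ with $\dot x,\dot y>0$, and it satisfies the Euler--Lagrange equations.
Reparametrize it so that $\sqrt{\dot x}+\sqrt{\dot y}=\lambda$, and set $a=\sqrt{\dot x}$, $b=\sqrt{\dot y}$.
The momenta are $1/a$ and $1/b$. The equations read $\frac d{ds}(1/a)=-\lambda_x$ and $\frac d{ds}(1/b)=-\lambda_y$, which is \eqref{eq:char}.

The first variation gives $\Gamma(p,q+(\delta,0))\ge\Gamma(p,q)+\delta/a(S)+o(\delta)$ for both signs of $\delta$.
So the partial derivative, when it exists, equals $1/a(S)$. It then determines the characteristic, by uniqueness for \eqref{eq:char}.

For the second variation, regard $a$ and $b$ as functions of $x$ and $y$ as in Sec.~\ref{sec:scheme}. For any curve,
\[
\frac{(\sqrt{\dot x}+\sqrt{\dot y})^2}{a+b}=\frac{\dot x}a+\frac{\dot y}b-\frac{ab}{a+b}\Big(\frac{\sqrt{\dot x}}a-\frac{\sqrt{\dot y}}b\Big)^2,
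\]
and the integral of the first two terms depends only on the endpoints.
Let $\eta$ be smooth and vanish at $0$ and $T$.
By this identity and Lem.~\ref{lem:osc}, the curve $s\mapsto\big(x(s+2\delta\eta(\ft(s))),y(s)\big)$ has action
\[
\Gamma(p,q)-\delta^2\int_0^T(\eta'^2-\kappa\eta^2)\,d\ft+o(\delta^2).
\]
The inequality follows by maximality and density.
\end{proof}

\begin{lem}\label{lem:null}
For almost every $q\in(0,\infty)^2$ the following holds. Every characteristic from $0$ to $q$ has $J(T)\ne0$ and, if $\lambda_{xy}(q)\ne0$, also $J(T)\ne T$.
\end{lem}

\begin{proof}
Let $\Phi(a_0,s)=(x(s),y(s))$ be the characteristic which starts at the origin with $a(0)=a_0$. This is a $C^1$ map on an open subset of $(0,\infty)^2$.
Write $\delta$ for $\partial/\partial a_0$ and put
\[
\xi=\frac{\delta x}{a^2}-\frac{\delta y}{b^2},\qquad\zeta=\delta a-\lambda_x\delta x=\lambda_y\delta y-\delta b.
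\]
Differentiating \eqref{eq:char} gives $\dot\xi=2(\frac1a+\frac1b)\zeta$ and $\dot\zeta=-a^2b^2\lambda_{xy}\xi$, with $\xi(0)=0$ and $\zeta(0)=1$.
In KPZ time this says that $\xi=2J$.
The Jacobian of $\Phi$ is $b^2\delta x-a^2\delta y=2a^2b^2J$. By Sard's theorem, the image of $\{J=0\}$ is a null set.

Now fix $a_0$. At a zero of $J(\ft)-\ft$ with $\ft>0$ and $\kappa(\ft)\ne0$, the second derivative of this function is $-\kappa(\ft)\ft\ne0$. Such zeros are isolated, hence countable.
By Fubini's theorem the set $\{J=\ft,\ \kappa\ne0\}$ is null, and so is its image under the $C^1$ map $\Phi$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:step}]
The function $\Gamma(0,q)$ is monotone in $q_1$, so by Lem.~\ref{lem:EL} the maximizer is unique for almost every $q$.
Its quadratic form is non-negative. If it vanishes at a non-zero $\eta\in H_0^1$, then $\eta$ minimizes it, so $\eta''+\kappa\eta=0$ and $J(T)=0$.
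By Lem.~\ref{lem:null}, almost every $q$ is regular.

At a regular point, \eqref{eq:positive} shows that Assum.~\ref{assum} holds with $\nu=-\infty$ and the narrow wedge $\fh_0$.
We have $\lfloor Nq\rfloor\to(0,T)$ and $N^{1/3}\fm(\lfloor Nq\rfloor)=N\Gamma(0,q)+O(1)$.
The two limits now follow from Thm.~\ref{thm:main} and Rem.~\ref{rem:main}(a).
\end{proof}

\subsection{Exponential moments}

By scale invariance, $\cL^\kappa(0,0;0,T)$ has the law of $T^{1/3}\cL^{\tilde\kappa}(0,0;0,1)$, where $\tilde\kappa(r)=T^2\kappa(Tr)$. Also $J_{\tilde\kappa}(1)=J_\kappa(T)/T$.
So we may take $T=1$. We write $Z^\kappa=\cL^\kappa(0,0;0,1)$ and $Z=Z^0$.

The variable $Z^\kappa$ increases with $\kappa$. The next lemma is a bound in the opposite direction.
It rests on the shear invariance known in physics as statistical tilt symmetry \cite{SVBO88}.

\begin{lem}\label{lem:monotone}
If $\kappa'\le\kappa$ are admissible, then for every $\sigma>0$,
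\[
\sqrt{J_\kappa(1)}\;\ee\,e^{\sigma Z^\kappa}\le\sqrt{J_{\kappa'}(1)}\;\ee\,e^{\sigma Z^{\kappa'}}<\infty.
\]
\end{lem}

\begin{proof}
For $x\in\rr^{n-1}$, with $x_0=x_n=0$, let
\begin{align*}
\mathcal A(x)&=\sum_{k=1}^n\Big(\cL\big(x_{k-1},\tfrac{k-1}n;x_k,\tfrac kn\big)+n(x_k-x_{k-1})^2\Big),\\
\langle x,H_\kappa x\rangle&=\sum_{k=1}^n\Big(n(x_k-x_{k-1})^2-\tfrac1n\kappa(\tfrac kn)x_k^2\Big),
\end{align*}
and set $Z_n^\kappa=\sup_x\{\mathcal A(x)-\langle x,H_\kappa x\rangle\}$.
The field $\mathcal A$ is stationary on $\rr^{n-1}$, because its summands are independent and stationary.

The leading principal minors $d_k$ of $H_\kappa/n$ satisfy
\[
d_k=\big(2-n^{-2}\kappa(\tfrac kn)\big)d_{k-1}-d_{k-2},\qquad d_{-1}=0,\quad d_0=1.
\]
This is the standard difference scheme for the Jacobi equation. So $d_{k-1}/n-J_\kappa(k/n)$ and $d_k-d_{k-1}-J_\kappa'(k/n)$ tend to $0$ uniformly in $k$.
Hence $H_\kappa$ is positive definite for large $n$, and $\det H_\kappa/\det H_0\to J_\kappa(1)$.

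Since $H_\kappa\le H_{\kappa'}$, there is a centered Gaussian vector $W$ with covariance $(H_\kappa^{-1}-H_{\kappa'}^{-1})/(2\sigma)$, independent of $\cL$.
The convolution formula for Gaussian densities reads
\[
\sqrt{\det H_\kappa}\;e^{-\sigma\langle x,H_\kappa x\rangle}=\sqrt{\det H_{\kappa'}}\;\ee_W\,e^{-\sigma\langle x-W,H_{\kappa'}(x-W)\rangle}.
\]
Multiply by $e^{\sigma\mathcal A(x)}$, take the supremum over $x$, and move it inside $\ee_W$. By the stationarity of $\mathcal A$,
\begin{equation}\label{eq:discrete}
\sqrt{\det H_\kappa}\;\ee\,e^{\sigma Z_n^\kappa}\le\sqrt{\det H_{\kappa'}}\;\ee\,e^{\sigma Z_n^{\kappa'}}.
\end{equation}
For $\kappa'=-\|\kappa\|_\infty$ we have $Z_n^{\kappa'}\le Z$. So \eqref{eq:discrete} bounds every positive exponential moment of $Z_n^\kappa$, uniformly in large $n$.
It therefore suffices to show that $Z_n^\kappa\to Z^\kappa$ almost surely, for each admissible $\kappa$.

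Sampling a fixed path at the times $k/n$ gives $\liminf Z_n^\kappa\ge Z^\kappa$.
Conversely, join the points of a maximizing vector by geodesics. This gives a path $\gamma_n$ with
\[
Z_n^\kappa=\ell(\gamma_n)+\frac1n\sum_k\kappa(\tfrac kn)\gamma_n(\tfrac kn)^2.
\]
The proof of Lem.~\ref{lem:compact} applies to $\ell(\gamma_n)$, with \eqref{eq:shape} in place of \eqref{eq:global} and the continuity of $\cL$ in place of Prop.~\ref{prop:coupling}(b). There is now no cubic term, and so no restriction on $\max|\gamma_n|$.
If $\max|\gamma_n|$ were unbounded, part (ii) would produce a non-zero $\eta\in H_0^1$ which violates \eqref{eq:positive}.
So it is bounded, and part (i) gives $\limsup Z_n^\kappa\le Z^\kappa$.
\end{proof}

We will use two known facts.
The first is a theorem of Ganguly, Hegde and Zhang \cite[Thm.~1.1]{GHZ23}. Let $\pi$ be the geodesic from $(0,0)$ to $(0,1)$. Then the law of $2h^{1/4}\pi$ given $Z>h$ converges in $C[0,1]$, as $h\to\infty$, to that of a standard Brownian bridge $B$.
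The second is the classical formula \cite{GY60}
\begin{equation}\label{eq:GY}
\ee\,e^{\frac12\int_0^1\kappa B^2}=J_\kappa(1)^{-1/2},\qquad\kappa\text{ admissible}.
\end{equation}

\begin{proof}[Proof of Thm.~\ref{thm:mgf}]
Let $\pp_\sigma$ be the probability measure with density proportional to $e^{\sigma Z}$. We have to show that $\ee_\sigma e^{\sigma(Z^\kappa-Z)}\to J_\kappa(1)^{-1/2}$.

Since $e^{\sigma Z}=\int\sigma e^{\sigma h}\uno{Z>h}\,dh$, the measure $\pp_\sigma$ is a mixture of the laws $\pp(\,\cdot\mid Z>h)$, with weights proportional to $e^{\sigma h}\pp(Z>h)\,dh$.
Because $\log\pp(Z>h)\sim-\frac43h^{3/2}$, these weights concentrate on $h=(1+o(1))\sigma^2/4$, and
\begin{equation}\label{eq:cubic}
\log\ee\,e^{\sigma Z}\sim\sigma^3/12.
\end{equation}
Hence $B_\sigma=\sqrt{2\sigma}\,\pi$ converges in law under $\pp_\sigma$ to $B$.
Using $\pi$ in \eqref{eq:curved} gives $\sigma(Z^\kappa-Z)\ge\frac12\int\kappa B_\sigma^2$. The lower bound follows from Fatou's lemma and \eqref{eq:GY}.

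By Lem.~\ref{lem:monotone}, it is enough to prove the upper bound when $\kappa=-k$ is a negative constant.
Fix $r\in(0,1)$ and $\vartheta\in\rr$, and put
\[
d(x,r)=\sigma\big(Z-\cL(0,0;x,r)-\cL(x,r;0,1)\big),\qquad V=\max_x\big\{\vartheta\sqrt{2\sigma}\,x-d(x,r)\big\}.
\]
The field $\cL(0,0;x,r)+\cL(x,r;0,1)+\frac{x^2}{r(1-r)}$ is stationary in $x$. Completing the square shows that $\sigma Z+V$ has the law of $\sigma Z+\vartheta^2r(1-r)/2$. Thus
\[
\ee_\sigma e^V=e^{\vartheta^2r(1-r)/2}=\ee\,e^{\vartheta B(r)}.
\]
On the other hand $V\ge\vartheta B_\sigma(r)$, so Fatou's lemma gives $\ee_\sigma[e^V-e^{\vartheta B_\sigma(r)}]\to0$.
As $B_\sigma(r)$ is tight, $V-\vartheta B_\sigma(r)\to0$ in $\pp_\sigma$-probability.

The variable $\Theta=\frac k2\int B_\sigma^2$ is tight under $\pp_\sigma$. Every $x$ with $d(x,r)\le\Theta$ satisfies
\[
\vartheta\big(\sqrt{2\sigma}\,x-B_\sigma(r)\big)\le\Theta+V-\vartheta B_\sigma(r).
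\]
Since $\vartheta$ can be taken large and of either sign, the quantity
\[
\delta(r)=\sup\big\{|\sqrt{2\sigma}\,x-B_\sigma(r)|:d(x,r)\le\Theta\big\}
\]
tends to $0$ in $\pp_\sigma$-probability. By Fubini's theorem, so does $\int_0^1(\delta\wedge1)$.

Any path $\gamma$ from $(0,0)$ to $(0,1)$ either has $\sigma(Z-\ell(\gamma))>\Theta$, or satisfies $d(\gamma(r),r)\le\Theta$ for all $r$. In both cases
\[
\sigma\Big(\ell(\gamma)-k\int_0^1\gamma^2-Z\Big)\le-\frac k2\int_0^1\big(|B_\sigma|-\delta\big)_+^2.
\]
So the right hand side bounds $\sigma(Z^{-k}-Z)$. It is non-positive and converges in law to $-\frac k2\int B^2$.
Bounded convergence and \eqref{eq:GY} complete the proof.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Thm.~\ref{thm:rigid}]
Let $q$ be a regular point which is also a Tracy--Widom point.
By Thm.~\ref{thm:mgf} and \eqref{eq:cubic}, the limit in Thm.~\ref{thm:step} is not constant.
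By the convergence of types theorem, $\cL^\kappa(0,0;0,T)$ has the law of $c_1\cL(0,0;0,T)+c_2$ for some $c_1>0$ and $c_2\in\rr$.
Comparing the logarithms of the exponential moments at order $\sigma^3$ gives $c_1=1$.
Thm.~\ref{thm:mgf} then says that $e^{\sigma c_2}\to\sqrt{T/J(T)}$. This forces $c_2=0$ and $J(T)=T$.

By Thm.~\ref{thm:step} and Lem.~\ref{lem:null}, almost every $q$ with $\lambda_{xy}(q)\ne0$ is regular and has $J(T)\ne T$. This proves the first claim.
If almost every $q$ is a Tracy--Widom point, then the open set $\{\lambda_{xy}\ne0\}\cap(0,\infty)^2$ is null, hence empty, and $\lambda$ is separable.
Conversely, if $\lambda$ is separable then $\kappa=0$, and every regular point is a Tracy--Widom point by Thm.~\ref{thm:step}.
\end{proof}

\appendix

\section{Convergence of the kernels}\label{sec:kernels}

Here we prove Prop.~\ref{prop:rows}.
We will show that the probability converges to a limit which depends only on $\ft$ and on the $\fy_k,\fx_l,\mathbf f_k,\mathbf g_l$, and not on $a$, $b$ or $z$.
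This is enough. Indeed, for $a=b=\frac12$ and $z=0$, $\cL_N$ is homogeneous exponential last passage percolation under its usual scaling, and this converges in law to $\cL$ uniformly on compact sets \cite{DV21}.

\begin{proof}[Proof of Prop.~\ref{prop:rows}]
Put $a_i=a(i/N)+z$ and $b_j=b(j/N)-z$. These numbers lie in a fixed compact subset of $(0,\infty)$.

\smallskip\noindent\underline{Step 1: reduction.}
Let $\varepsilon=N^{-2}$. The weights $\lfloor\omega_v^0/\varepsilon\rfloor$ are those of Sec.~\ref{sec:formula}, with $\alpha_i=e^{-\varepsilon a_i}$ and $\beta_j=e^{-\varepsilon b_j}$. They satisfy $|L^0-\varepsilon L^{\rm g}|\le C/N$.
To each of the cells $w=u_k$ or $v_l$ we attach a copy of $\zz$, rescaled by
\[
\fr=\varepsilon N^{-1/3}x-\fm_z(w).
\]
We embed the corresponding $\ell^2(\zz)$ isometrically in $L^2(\rr,d\fr)$ as step functions.

Relabel the rows and columns so that $u_1=(1,1)$, and assign the value $-\infty$ to the columns which contain no $u_k$.
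Our probability then lies between two probabilities of the form \eqref{eq:formula}. In both, the values $f_k$ and $g_l$ attached to $u_k$ and $v_l$ rescale to $\mathbf f_k+o(1)$ and $\mathbf g_l+o(1)$.
For large $N$ the $g_l$ are increasing and exceed all the $f_k$, and all the $u_k$ are to the left of all the $v_l$.
So Thm.~\ref{thm:formula} applies.

Write $Q_k=Q_{u_k}$. Expanding $I-A_{l'}$ in \eqref{eq:TK} shows that $\sK_{ll'}$ is the sum, over $k_1<\dotsm<k_r$, of
\begin{equation}\label{eq:expansion}
(-1)^{r-1}\big[\chi_{g_l}R_l^{-1}Q_{k_1}\bar\chi_{f_{k_1}}\big]\,Q_{k_1}^{-1}Q_{k_2}\,\bar\chi_{f_{k_2}}\dotsm Q_{k_{r-1}}^{-1}Q_{k_r}\,\big[\bar\chi_{f_{k_r}}Q_{k_r}^{-1}R_{l'}\chi_{g_{l'}}\big].
\end{equation}

\smallskip\noindent\underline{Step 2: the random walk factors.}
For $k<k'$, the operator $Q_k^{-1}Q_{k'}$ is the product of the $U_i$ over the columns between $u_k$ and $u_{k'}$.
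It is the transition operator of a sum of independent geometric variables, and in particular it is a contraction.
In the rescaled variables this sum has mean $o(1)$ and variance
\[
N^{-2/3}\sum_i a_i^{-2}+o(1)\longrightarrow2(\fy_{k'}-\fy_k).
\]
By Lyapunov's central limit theorem, the operator converges strongly to $e^{(\fy_{k'}-\fy_k)\partial^2}$.
In the same way, $R_l^{-1}R_{l'}\to e^{(\fx_{l'}-\fx_l)\partial^2}$ for $l<l'$.
The projections also converge strongly, and therefore so does $\sT^{-1}=\sum_{h<M}(I-\sT)^h$.

\smallskip\noindent\underline{Step 3: the bracketed factors.}
Fix $k$ and $l$, and let $i$ and $j$ range over the columns and rows of $[u_k,v_l]$. There are of order $N$ of each.
The generating function of $Q_k^{-1}R_l(0,\cdot)$ is
\[
\prod_i\frac{1-\alpha_i}{1-\alpha_i\zeta}\prod_j\frac{1-\beta_j/\zeta}{1-\beta_j}.
\]
For $y>x$, its coefficient of $\zeta^{y-x}$ is obtained from the residues at the points $1/\alpha_i$.
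Substitute $\zeta=e^{\varepsilon w}$. For bounded $w$, each factor equals $\frac{a_i}{a_i-w}$ or $\frac{b_j+w}{b_j}$ up to a relative error $O(\varepsilon)$.
So the rescaled kernel of $Q_k^{-1}R_l$ at $(\fr,\fr')$ is
\begin{equation}\label{eq:contour}
-\frac{N^{1/3}}{2\pi\I}\oint e^{F(w)-N^{1/3}\mathbf dw}\big(1+O(N^{-1})\big)\,dw,
\end{equation}
where $\mathbf d=\fr'-\fr+o(1)$, the contour encloses the $a_i$, and
\[
F(w)=\sum_i\Big(-\log\big(1-\tfrac w{a_i}\big)-\tfrac w{a_i}\Big)+\sum_j\Big(\log\big(1+\tfrac w{b_j}\big)-\tfrac w{b_j}\Big).
\]
Because of the projections in \eqref{eq:expansion}, we only need to consider $\mathbf d\ge-C$.

We take the contour to be the boundary of the trapezoid $\{N^{-1/3}\le\Re w\le\rho_0,\ |\Im w|\le\Re w\}$, with $\rho_0\ge2\max a_i$ a large constant.
On its right side, $\Re F\le-cN\rho_0+CN\log(1+C\rho_0)\le-N$.
On the two slanted sides $w=\rho e^{\pm\I\pi/4}$, so $\Re w^2=0$, and
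\[
\rho\frac d{d\rho}\Re F=\Re\Big[\sum_i\frac{w^3}{a_i^2(a_i-w)}+\sum_j\frac{w^3}{b_j^2(b_j+w)}\Big]
=-\frac{\rho^3}{\sqrt2}\Big[\sum_i\frac1{a_i|a_i-w|^2}+\sum_j\frac1{b_j|b_j+w|^2}\Big].
\]
Integrating from $\rho=0$ gives $\Re F\le-cN|w|^3$ on these sides.
Finally, Taylor's formula and the hypotheses of the proposition give
\[
F(N^{-1/3}\tilde w)\longrightarrow\tfrac{\ft}3\tilde w^3+(\fx_l-\fy_k)\tilde w^2
\]
locally uniformly in $\tilde w$. This also controls the left side.

Thus, in the variable $\tilde w=N^{1/3}w$, we have $\Re\tilde w\ge1$ and $\Re F\le C-c|\tilde w|^3$ on the whole contour.
It follows that \eqref{eq:contour} is bounded by $Ce^{-\mathbf d}$, and that it converges to
\[
\frac1{2\pi\I}\int_{e^{-\I\pi/4}\infty}^{e^{\I\pi/4}\infty}e^{\frac\ft3\tilde w^3+(\fx_l-\fy_k)\tilde w^2-(\fr'-\fr)\tilde w}\,d\tilde w.
\]
By dominated convergence, $\bar\chi_{f_k}Q_k^{-1}R_l\chi_{g_l}$ converges in Hilbert--Schmidt norm.
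The transpose of $R_l^{-1}Q_k$ is obtained from $Q_k^{-1}R_l$ by exchanging the $a_i$ with the $b_j$. So the first bracket in \eqref{eq:expansion} converges as well, with the sign of $\fx_l-\fy_k$ reversed.

\smallskip\noindent\underline{Step 4: conclusion.}
Hilbert--Schmidt convergence is preserved under left multiplication by uniformly bounded, strongly convergent operators.
A product of two Hilbert--Schmidt convergent sequences converges in trace norm.
Hence $\sT^{-1}\sK$ converges in trace norm, and its Fredholm determinant converges.
None of the limiting operators depends on $a$, $b$ or $z$.
\end{proof}

\begin{thebibliography}{SVBO88}

\bibitem[BBS+06]{BBS+06} E. Bachmat, D. Berend, L. Sapir, S. Skiena and N. Stolyarov. Analysis of aeroplane boarding via spacetime geometry and random matrix theory. \emph{J. Phys. A} 39 (2006).

\bibitem[BGS26]{BGS26} J. Butt, N. Georgiou and E. Scalas. Hydrodynamic limits for TASEP with space-time discontinuities. arXiv:2605.13512.

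\bibitem[BLR20]{BLR20} G. Barraquand, P. Le Doussal and A. Rosso. Stochastic growth in time-dependent environments. \emph{Phys. Rev. E} 101 (2020).

\bibitem[BLSZ23]{BLSZ23} E. Bisi, Y. Liao, A. Saenz and N. Zygouras. Non-intersecting path constructions for TASEP with inhomogeneous rates and the KPZ fixed point. \emph{Comm. Math. Phys.} 402 (2023).

\bibitem[BP08]{BP08} A. Borodin and S. P\'ech\'e. Airy kernel with two sets of parameters in directed percolation and random matrix theory. \emph{J. Stat. Phys.} 132 (2008).

\bibitem[Cal15]{Cal15} J. Calder. Directed last passage percolation with discontinuous weights. \emph{J. Stat. Phys.} 158 (2015).

\bibitem[CR97]{CR97} P. Covert and F. Rezakhanlou. Hydrodynamic limit for particle systems with nonconstant speed parameter. \emph{J. Stat. Phys.} 88 (1997).

\bibitem[DOV22]{DOV22} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

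\bibitem[DV21]{DV21} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem[DZ24]{DZ24} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

\bibitem[EJS20]{EJS20} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.

\bibitem[Emr16]{Emr16} E. Emrah. Limit shapes for inhomogeneous corner growth models with exponential and geometric weights. \emph{Electron. Commun. Probab.} 21 (2016).

\bibitem[GHZ23]{GHZ23} S. Ganguly, M. Hegde and L. Zhang. Brownian bridge limit of path measures in the upper tail of KPZ models. arXiv:2311.12009.

\bibitem[GKS10]{GKS10} N. Georgiou, R. Kumar and T. Sepp\"al\"ainen. TASEP with discontinuous jump rates. \emph{ALEA} 7 (2010).

\bibitem[GY60]{GY60} I. M. Gelfand and A. M. Yaglom. Integration in functional spaces and its applications in quantum physics. \emph{J. Math. Phys.} 1 (1960).

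\bibitem[Joh00]{Joh00} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).

\bibitem[JR22]{JR22} K. Johansson and M. Rahman. On inhomogeneous polynuclear growth. \emph{Ann. Probab.} 50 (2022).

\bibitem[KPS19]{KPS19} A. Knizel, L. Petrov and A. Saenz. Generalizations of TASEP in discrete and continuous inhomogeneous space. \emph{Comm. Math. Phys.} 372 (2019).

\bibitem[MQR21]{MQR21} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

\bibitem[MR25]{MR25} K. Matetski and D. Remenik. Exact solution of TASEP and variants with inhomogeneous speeds and memory lengths. \emph{Electron. J. Probab.} 30 (2025), no.~167.

\bibitem[NQR20]{NQR20} M. Nica, J. Quastel and D. Remenik. Solution of the Kolmogorov equation for TASEP. \emph{Ann. Probab.} 48 (2020).

\bibitem[Rai00]{Rai00} E. M. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.

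\bibitem[RT08]{RT08} L. T. Rolla and A. Q. Teixeira. Last passage percolation in macroscopically inhomogeneous media. \emph{Electron. Commun. Probab.} 13 (2008).

\bibitem[SVBO88]{SVBO88} U. Schulz, J. Villain, E. Br\'ezin and H. Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51 (1988).

\end{thebibliography}

\end{document}
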